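\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\R}{\mathbb R}
\newcommand{\heat}{(\partial_t-\Delta)}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

\title[Optimal estimates for Ricci flow of non-collapsed three-manifolds]
{The optimal lifespan and curvature bound for the Ricci flow of non-collapsed three-manifolds with Ricci curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g_0)$ be a complete three-manifold with $\Ric\ge-1$ whose unit balls have volume at least $v$. We show that a complete Ricci flow starting from $g_0$ exists for time $cv$ and satisfies $|\Rm|\le C/(vt)$, where $c$ and $C$ are universal. Both bounds are optimal up to these constants. The same estimates hold for flows coming out of Gromov--Hausdorff limits of such manifolds.
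\end{abstract}
\maketitle

\section{Introduction and statement of results}

We study the Ricci flow $\partial_tg=-2\Ric$ starting from a smooth, complete, connected three-manifold $(M,g_0)$ without boundary such that
\begin{itemize}
\item[(a)] $\Ric(g_0)\ge-1$,
\item[(b)] $|B_0(x,1)|\ge v>0$ for all $x\in M$.
\end{itemize}
Here $B_t$ and $d_t$ are the balls and the distance of $g(t)$, and $|\cdot|$ is volume.

Under an additional assumption at infinity, M.~Simon \cite[Theorem 1.9]{Si} constructed a flow on an interval $[0,T(v))$ with $\Ric\ge-Q(v)$ and $|\Rm|\le Q(v)/t$, together with volume and distance estimates. The additional assumption has since been removed \cite{Ho,ST1,ST2}. In these papers $T(v)$ and $Q(v)$ come from compactness arguments. Two examples limit how good they can be.

\begin{exam}\label{ex1}
For small $\rho$, the cylinder $S^2(\rho)\times\R$ satisfies (a) and (b) with $v=4\pi\rho^2$. Its complete Ricci flow is unique \cite{Ch} and becomes singular at time $v/8\pi$. Thus $T(v)\le v/8\pi$.
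\end{exam}

\begin{exam}\label{ex2}
The expanding soliton on $\R^2$ coming out of the cone of angle $2\pi a<2\pi$ has positive Gauss curvature, with maximum $(1-a)/(2at)$. Its product with $\R$, started at any positive time, satisfies (a) and (b) with $v=4\pi a/3$. Starting it at an arbitrarily small time shows that $Q(v)\ge c/v$ for small $v$, however small $T(v)$ is chosen.
\end{exam}

We prove that these examples are the worst cases.

\begin{theo}\label{main}
There are universal constants $c,C>0$ with the following property. If $(M,g_0)$ satisfies {\rm(a)} and {\rm(b)}, then there is a smooth complete Ricci flow $(M,g(t))_{t\in[0,cv]}$ with $g(0)=g_0$ such that, for $0\le s\le t\le cv$ and $t>0$,
\begin{itemize}
\item[(a$_t$)] $\Ric(g(t))\ge-2(1+tR)\ge-C/v$,
\item[(b$_t$)] $|B_t(x,1)|\ge cv$ for all $x\in M$,
\item[(c$_t$)] $|\Rm(g(t))|\le C/(vt)$,
\item[(d$_t$)] $e^{C(t-s)/v}d_s\ge d_t\ge d_s-C(\sqrt t-\sqrt s)/\sqrt v$.
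\end{itemize}
\end{theo}

Here $R$ is the scalar curvature. No upper curvature bound and no condition at infinity is assumed.

\begin{rema}
By scaling, if $\Ric(g_0)\ge-\rho^{-2}$ and $|B_0(x,\rho)|\ge v\rho^3$ for all $x$, then the lifespan is at least $cv\rho^2$, and (c$_t$) is unchanged. The optimality we claim concerns the lifespan and (c$_t$).
\end{rema}

\begin{coro}\label{cor}
{\rm(i)} Every pointed Gromov--Hausdorff limit of manifolds satisfying {\rm(a)} and {\rm(b)} is the limit as $t\searrow0$ of a smooth complete Ricci flow on $(0,cv)$ satisfying {\rm(a$_t$)--(d$_t$)} for $s>0$.

{\rm(ii)} Let $g(t)$, $t>0$, be a complete three-dimensional expanding soliton with bounded curvature at each time, $\Ric\ge0$, and asymptotic volume ratio $v>0$. Then $|\Rm|\le C/(vt)$.
\end{coro}

\section{Previous results}

Hochard \cite{Ho} proved short time existence under (a) and (b) alone. Simon and Topping \cite{ST1,ST2} added the Ricci, volume and distance estimates and localised them. There are versions in higher dimensions \cite{BCW} and under a Kato bound \cite{Le}. In these results the curvature bound rests on Perelman's theorem that non-flat ancient solutions have zero asymptotic volume ratio \cite[11.4]{Pe}, or on a generalisation of it. That theorem gives no rate in $v$.

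For $\Ric\ge0$, Lai \cite{La} constructed a possibly incomplete flow without assuming (b). Under a negative lower curvature bound, Peachey \cite{Pea} showed that (b) cannot be dropped.

Several ideas below are borrowed. The evolution of the area of minimal surfaces under Ricci flow was used by Hamilton \cite{Ha}, Perelman, and Colding--Minicozzi \cite{CM}. Lemma \ref{ricci} is a variant of \cite[Lemma 5.1]{Si}. The estimate for $\partial_t\varphi$ in Lemma \ref{heat} follows Bamler--Zhang \cite{BZ}, and the computation in Lemma \ref{tv} is akin to that of Anderson--Chow \cite{AC}. Lemma \ref{bubble} uses Gromov's $\mu$-bubbles \cite{Gr}. Lemma \ref{mink} is a rough local form of the Minkowski inequality of Benatti--Fogagnolo--Mazzieri \cite{BFM}. The use of a conformal factor to absorb negative Ricci curvature is taken from Carron--Mondello--Tewodrose \cite{CMT}.

\section{Methods and structure of this paper}

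We assume $|\Rm|\le K/(vt)$ for a large $K$, and improve this to $|\Rm|\le C\sqrt K/(vt)$. The main step is to show that, at time $t$, balls of suitable radius $\rho$ have volume at least $c\sqrt{vt}\,\rho^2$. This grows quadratically in $\rho$, while Bishop--Gromov comparison gives only $cv\rho^3$.

The reason for the gain is as follows. Least area spheres around an obstacle lose area at a rate very close to $8\pi$, whatever the size of the obstacle. Hence the difference between the areas belonging to two nested obstacles is almost constant in time. At time zero a Minkowski inequality bounds this difference from below.

Sections \ref{s4} and \ref{s5} contain preliminary estimates. Section \ref{s6} treats the initial time and does not involve Ricci flow. Section \ref{s7} proves the volume bound, and Section \ref{s8} turns it into a curvature bound. The theorem is proved in Section \ref{s9}.

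Throughout, $c$ and $C$ are positive universal constants which may change from line to line. In particular they do not depend on $K$. We write $P(E)$ for perimeter and $\Omega_s$ for the closed $s$-neighbourhood of $\Omega$. For a surface $\Sigma$ with outward normal $n$, mean curvature $H$ and Gauss curvature $K_\Sigma$, the Gauss equation reads
\begin{equation}\label{gauss}
H^2-|A|^2-\Ric(n,n)=2K_\Sigma-(R-\Ric(n,n)).
\end{equation}
Besides standard comparison geometry, Shi's estimates and the regularity theory for perimeter minimisers, we use the following results.

\begin{itemize}
\item[(F1)] \cite[Theorem 1.7]{ST2} Under (a) and (b) there is a smooth complete flow from $g_0$ on a short time interval, on which $\Ric$ is bounded below, $t|\Rm|$ is bounded, and the volumes of unit balls have a positive lower bound. None of these constants will enter our estimates.
\item[(F2)] \cite[8.3]{Pe} If $|\Rm|\le Q/t$, then $d_t\ge d_s-C\sqrt Q(\sqrt t-\sqrt s)$ for $s\le t$. If also $Q\ge1$, then $\heat d_t(x,\cdot)\ge-CQ/\sqrt t$ where $d_t(x,\cdot)\ge\sqrt t$.
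\item[(F3)] \cite[Section 3]{Ba} For a complete flow of bounded curvature, let $\nu_{x,t;s}$ be the conjugate heat kernel measure. There is a point $z$ with $\int d_s^2(z,\cdot)\,d\nu_{x,t;s}\le C(t-s)$. We call $z$ a \emph{centre} of $(x,t)$ at time $s$.
\item[(F4)] \cite{Pt} On a complete three-manifold with $\sec\ge-1$, we have $\int_{B(x,1)}R\le C$ for every $x$.
\item[(F5)] \cite[Theorem 7]{MY} For a compact three-manifold with convex boundary, $\pi_2$ is generated as a $\pi_1$-module by spheres $f_1,\dots,f_k$, where $f_j$ has least area among the spheres outside the submodule generated by $f_1,\dots,f_{j-1}$. Each $f_j$ is an embedding or doubly covers an embedded projective plane.
\end{itemize}

\section{Bounds on the curvature from below}\label{s4}

\begin{lemm}\label{ricci}
Let $g(t)$, $t\in[0,T]$, be a smooth complete three-dimensional flow with $t|\Rm|$ bounded and $\Ric\ge-k$ for some $k\ge0$. Then $\sec\ge-k-1/t$. If $\Ric(g(0))\ge-1$, then $R\ge-3$, and $\Ric\ge-2(1+tR)$ for $t\le1/4$.
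\end{lemm}

\begin{proof}
Let $\lambda_1\le\lambda_2\le\lambda_3$ be twice the principal sectional curvatures, so that $R=\sum\lambda_i$. In the barrier sense, $\heat\lambda_1\ge\lambda_1^2+\lambda_2\lambda_3$. Where $\lambda_1\le-2k$ we have $\lambda_2\ge0$, so $\heat\lambda_1\ge\lambda_1^2$ there. Applying the maximum principle from arbitrarily small positive times gives the first claim.

The bound $R\ge-3$ is in \cite{Ch}. Put $e=-(\lambda_1+\lambda_2)$ and $W=1+tR\ge1/4$. Then $\heat e\le\lambda_3e$. Since $2|\Ric|^2-\lambda_3R=\lambda_1^2+\lambda_1\lambda_2+\lambda_2^2\ge0$, we also have $\heat W\ge\lambda_3W-e$. Hence $y=e/W$ satisfies
\[
\heat y\le2\nabla\log W\cdot\nabla y+y^2\qquad\text{where }y>0.
\]
The function $y$ is bounded above, and $|\nabla\log W|=O(t^{-1/2})$ by Shi's estimates. The maximum principle therefore applies, with barriers $\varepsilon e^{Nt}(\max(d_t(x,\cdot),\sqrt t)+N\sqrt t)$ for large $N$ supplied by (F2). It gives $y\le2/(1-2t)\le4$.
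\end{proof}

We will often combine the first claim with the identity
\begin{equation}\label{tang}
R-\Ric(n,n)=R/2+\sec(n^\perp).
\end{equation}

\section{Heat equations and separating surfaces}\label{s5}

\begin{defi}
Fix $K\ge1$. A smooth complete flow $(M^3,g(t))_{t\in[0,1]}$ is \emph{$r$-controlled} if
\[
|\Rm|\le Kr^2/t,\qquad\Ric\ge-10^{-4},\qquad|B_t(y,\rho)|\ge r^{-40}\rho^3\quad\text{for all }y,\ t,\ \rho\le1.
\]
We always take $r$ large depending on $K$.
\end{defi}

We call solutions of $\partial_t\varphi=\Delta\varphi$ \emph{forward} solutions, and solutions of $\partial_t\psi=-\Delta\psi$ \emph{backward} solutions. All solutions considered have at most exponential growth.

\begin{lemm}\label{heat}
On an $r$-controlled flow, let $\varphi$ be a forward and $\psi$ a backward solution on $[s,t_1]\subset(0,1]$. Suppose $\varphi(\cdot,s)$ and $\psi(\cdot,t_1)$ are $1$-Lipschitz.
\begin{itemize}
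\item[(i)] We have $|\nabla\varphi|\le1$, $|\nabla\psi|\le2$, and
\[
|\partial_t\varphi|\le\frac R2+2+\frac3{t-s},\qquad|\nabla^2\varphi|\le C\Big(\frac{\sqrt K\,r}{\sqrt t}+\frac1{\sqrt{t-s}}\Big).
\]
The last bound also holds for $\psi$, with $t_1-t$ in place of $t-s$. In particular, $\varphi$ and $\psi$ change by at most $C\sqrt K\,r$ at each point.
\item[(ii)] Let $f$ be $\varphi$ or $\psi$, and let $\lambda\in\R$. If $\Theta$ solves the same equation as $f$ and starts below $e^{\lambda f}$, then $\Theta\le e^{\lambda f+4\lambda^2(t_1-s)}$.
\item[(iii)] If $z$ is a centre of $(x,t_1)$ at time $s$, then $|\psi(z,s)-\psi(x,t_1)|\le C\log r$.
\item[(iv)] Let $s\ge r^{-100}$ and $0\le k\le2$. Let $h>0$ solve $\partial_th=\Delta h+(R+k)h$, with $|\nabla\log h|\le r^C$ at time $s$. Then $|\nabla\log h|\le r^C$ on $[s,t_1]$, with a larger $C$. Moreover, $e^{-kt}\int h\Theta$ is constant for every backward solution $\Theta$ with compactly supported final data.
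\end{itemize}
\end{lemm}

\begin{proof}
(i) The gradient bounds follow from
\begin{equation}\label{boch}
\heat|\nabla\varphi|^2=-2|\nabla^2\varphi|^2,\qquad(-\partial_t-\Delta)|\nabla\psi|\le-2\Ric(n,n)|\nabla\psi|,
\end{equation}
where $n=\nabla\psi/|\nabla\psi|$. The Hessian bounds are interior estimates at the curvature scale. Since $\heat\Delta\varphi=2\langle\Ric,\nabla^2\varphi\rangle$, the function $Z=\pm\Delta\varphi+|\nabla\varphi|^2-R/2$ satisfies $\heat Z\le-|\nabla^2\varphi|^2$. This is at most $-(Z-2)^2/3$ where $Z\ge2$. Hence $Z\le2+3/(t-s)$.

(ii) The function $e^{\lambda f+4\lambda^2\tau}$ is a supersolution, where $\tau$ is the time elapsed.

(iii) Put $d=d_s(z,\cdot)$. Let $U$ be the forward solution from $e^{-3d}$ at time $s$, and $\Theta$ the backward solution from $e^{-\psi}$ at time $t_1$. The forward solution from $d$ is at most $C$ on $B_{t_1}(x,1)$. By Jensen's inequality, $U\ge c$ on this ball. Also $\frac d{dt}\int U\Theta=-\int RU\Theta\le\int U\Theta$. Using (ii) and volume comparison,
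\[
cr^{-40}e^{-\psi(x,t_1)}\le\int e^{-3d-\psi(\cdot,s)}\le e^{-\psi(z,s)}\int e^{-d}\le Ce^{-\psi(z,s)}.
\]
Apply the same argument to $-\psi$.

(iv) We have $\heat|\nabla\log h|\le2\nabla\log h\cdot\nabla|\nabla\log h|+|\nabla R|$, and $|\nabla R|\le r^C$ by Shi's estimates. The last claim follows by differentiating.
\end{proof}

The forward solution from $d_0(z,\cdot)$ at time $0$ is defined as a limit of the solutions from $d_s(z,\cdot)$ at times $s\searrow0$. It satisfies (i) with $s=0$.

\begin{lemm}\label{tv}
On an $r$-controlled flow, let $\Theta$ be the backward solution whose value at time $1$ is the indicator function of a region with compact smooth boundary $\Sigma$. Then $\int_M|\nabla\Theta|\le C\int_\Sigma(R+2)$ at all times in $(0,1)$, where the right side is computed at time $1$.
\end{lemm}

\begin{proof}
Let $\mu_1\le\mu_2\le\mu_3$ be the Ricci eigenvalues. By \eqref{boch},
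\[
-\frac d{dt}\int(R+2)|\nabla\Theta|\le\int\big[(R+2)(R-2\mu_1)-2|\Ric|^2\big]|\nabla\Theta|.
\]
The bracket equals $2R-4\mu_1-3\mu_1^2-(\mu_2-\mu_3)^2$, which is at most $2(R+2)$. Since $R+2\ge1$, the claim follows by mollifying the final data.
\end{proof}

\begin{lemm}\label{bubble}
Let $M^3$ be complete and simply connected, let $\ell\ge1$, and let $d(x,y)>3\ell$. There is a closed connected surface $\Sigma\subset B(x,3\ell)\setminus B(x,\ell)$ separating $x$ from $y$, with
\[
\area(\Sigma)\le C|B(x,3\ell)|/\ell,\qquad\int_\Sigma R\le4\pi\chi(\Sigma)+C\area(\Sigma).
\]
\end{lemm}

\begin{proof}
Smooth $d(x,\cdot)$. By the coarea formula, choose a sublevel set $E_0$ whose boundary lies in the middle half of the annulus and satisfies the area bound. Let $h$ be a rescaled tangent function of the smoothed distance which vanishes on $\partial E_0$, tends to $+\infty$ at the inner edge of the annulus, and tends to $-\infty$ at the outer edge. We can arrange that $|\nabla h|\le h^2/2+C/\ell^2$.

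The functional $P(E)+\int_{E\triangle E_0}|h|$ has a smooth minimiser with boundary inside the annulus \cite{Gr}, and $P(E)\le P(E_0)$. On each boundary component, stability and \eqref{gauss} give $\int(R+h^2-2|\nabla h|)\le4\pi\chi$. As $M$ is simply connected, one component separates $x$ from $y$.
\end{proof}

\section{Growth of the least enclosing area}\label{s6}

In this section $\Gamma$ is a large and $\eta$ a small universal constant.

\begin{defi}
A complete, simply connected $(M^3,g)$ is \emph{$r$-tame} if
\[
|B(y,r)|\ge\Gamma r\ \text{ for all }y,\qquad Rg-\Ric\ge-\eta r^{-2}g,
\]
and there is a smooth function $q$ with
\[
|q|+r|\nabla q|\le\eta,\qquad\Ric\ge(\Delta q-\eta r^{-2})g.
\]
A set is \emph{small} if its volume is at most $\Gamma r/10$.
\end{defi}

Give $M$ the metric $\tilde g=e^{2q}g$ and the measure $e^{-q}d\mathrm{vol}_{\tilde g}$. The Bakry--\'Emery tensor of this \emph{weighted structure} is
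\begin{equation}\label{BE}
\widetilde{\Ric}+\tilde\nabla^2q=\Ric-(\Delta q)g-dq\otimes dq\ge-k\tilde g,\qquad k=4\eta r^{-2}.
\end{equation}
Since $|\nabla q|\le\eta/r$, the structure satisfies $CD(-r^{-2},4)$. So volume doubling and the $L^1$ Poincar\'e inequality hold up to scale $10r$ with universal constants. We need three standard consequences, which hold both for $g$ and for the weighted structure.

First, a small set $E$ has density at most $1/2$ in all balls of radius $\min\{r,Cr(|E|/\Gamma r)^{1/4}\}$. Summing the Poincar\'e inequality over a covering gives
\begin{equation}\label{iso}
P(E)\ge c\,\Gamma\,(|E|/\Gamma r)^{3/4},\qquad\text{and hence}\qquad|E|\le C_1rP(E),
\end{equation}
with $c$ and $C_1$ independent of $\Gamma$. We take $\Gamma$ much larger than $10^5C_1$.

Second, let $P(E)\le1000$. Then each $r$-ball lies almost entirely in $E$ or almost entirely in its complement. By connectedness, the same alternative holds for all balls. Thus
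\begin{equation}\label{dich}
\min\{|E|,|M\setminus E|\}\le C_1rP(E).
\end{equation}

Third, let $0\le\lambda\le1/(2C_1r)$, and minimise $P(E)-\lambda|E|$ among small sets containing a given compact obstacle. Suppose some competitor has perimeter at most $300$. By \eqref{iso} the functional is at least $P(E)/2$. So mass escaping to infinity does not lower it, and a minimiser exists. Minimisers have $|E|\le600C_1r$, so the volume constraint is inactive. They lie within distance $r$ of the obstacle, since otherwise the density estimate derived from \eqref{iso} would give $|E|\ge c\Gamma r$.

We will also use the following observation. Let $\Omega$ be a compact $C^{1,1}$ domain and $E\supset\Omega$. For small $s$, integrate $\Delta d(\Omega,\cdot)$ over $\Omega_s\setminus E$ and use the submodularity of perimeter. This gives
\begin{equation}\label{calib}
P(E\cup\Omega_s)-P(E)\le P(\Omega_s)-P(E\cap\Omega_s)\le s\int_{\partial\Omega}H^++o(s).
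\end{equation}

\begin{lemm}\label{mink}
Let $M$ be $r$-tame, and let $\Omega$ be a small compact $C^{1,1}$ domain with $P(\Omega)\le200$. Suppose every small set containing $\Omega$ has perimeter at least $1$. Then $\int_{\partial\Omega}H^+\ge c/r$.
\end{lemm}

\begin{proof}
We work in the weighted structure. This changes $\int H^+$ by at most a factor $2$ and an error $C\eta/r$. Put
\[
G(\lambda,s)=\min\{P(E)-\lambda|E|:E\supset\Omega_s\text{ small}\},\qquad\lambda_1=\frac1{4C_1r}.
\]
For $0\le\lambda\le\lambda_1$ and small $s>0$, let $E$ and $E'$ be minimisers for $G(\lambda,0)$ and $G(\lambda+ks,s)$. Comparing with $E\cap E'$ and $E\cup E'$ shows that $E\subset E'$.

We claim that $E_s\subset E'$. Otherwise there are closest points $p\in\partial E$ and $p'\in\partial E'$ at distance $d<s$. Then $p\notin\Omega$, so $\partial E$ is smooth near $p$ and has mean curvature $\lambda$. By \eqref{BE} and the Riccati equation, the parallel surface at distance $d$ has mean curvature at most $\lambda+kd$ at $p'$, in the barrier sense. It touches $\partial E'$ from inside. This is impossible, because outward variations of $E'$ show that $\partial E'$ has mean curvature at least $\lambda+ks$ in the viscosity sense.

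By the coarea formula, $|E'|-|E|\ge s/2$. The function $G$ is concave in $\lambda$, and its derivative is almost everywhere minus the volume of a minimiser. So $J(\lambda)=G(\lambda+ks,s)-G(\lambda,0)$ satisfies $J'\le-s/2$ almost everywhere. On the other hand,
\[
J(\lambda_1)\ge-600C_1r\,ks,\qquad J(0)\le G(0,s)-G(0,0)\le s\int_{\partial\Omega}H^++o(s),
\]
by \eqref{calib}. Hence $\int H^+\ge\lambda_1/2-C\eta/r$.
\end{proof}

The lower bound on the perimeter can be replaced by the absence of small enclosing spheres.

\begin{lemm}\label{growth}
Let $M$ be $r$-tame, let $\Omega$ be a compact connected domain, and put
\[
f(s)=\inf\{P(E):E\supset\Omega_s\text{ small}\}\in[0,\infty].
\]
Suppose $f(0)\le100$. Suppose also that no sphere of area at most $1$ bounds a region $E$ with $\Omega\subset E\subset\Omega_{2r}$. Then $f(s)\ge f(0)+\gamma s/r$ for $0\le s\le r$, with $\gamma>0$ universal.
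\end{lemm}

\begin{proof}
Put $p(s)=f(0)+\gamma(s/r+s^2/r^2)$, and suppose $f<p$ somewhere in $[0,r]$. The function $f$ is non-decreasing and lower semicontinuous, and $f(r)=\infty$. So $f-p$ has a negative minimum at some $s\in(0,r)$. Let $E$ realise $f(s)\le101$. Then $E\subset\Omega_{2r}$.

The boundary $\partial E$ is $C^{1,1}$ and has $H\ge0$. For $C^2$ obstacles this is \cite[Theorem 1.3]{HI}. For $\Omega_s$ one uses its uniform interior ball condition. This condition makes $E$ a $\Lambda$-minimiser of perimeter, so $\partial E$ is $C^{1,\alpha}$ with bounded mean curvature. Harnack's inequality then gives quadratic separation from the tangent ball at contact points, and interior estimates apply elsewhere.

By minimality $E$ is connected. So is its complement: by \eqref{dich} exactly one complementary component is not small, and the others could be filled in. As $M$ is simply connected, $\partial E$ is connected and orientable.

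The parallel domain of $E$ at small signed distance $\delta$ is a competitor for $f(s+\delta)$. The first and second order conditions at the minimum therefore give
\[
\int_{\partial E}H=p'(s)\le\frac{3\gamma}r,\qquad\int_{\partial E}\big(H^2-|A|^2-\Ric(n,n)\big)\ge\frac{2\gamma}{r^2}.
\]
By \eqref{gauss}, $4\pi\chi(\partial E)\ge(2\gamma-101\eta)r^{-2}$, which is positive if $\eta\ll\gamma$. So $\partial E$ is a sphere, and hence $P(E)>1$. Lemma \ref{mink} now applies to $E$. For small $\gamma$ it contradicts the bound on $\int H$.
\end{proof}

\section{Bounding the volume from below using minimal spheres}\label{s7}

\begin{prop}\label{key}
Let $K$ be larger than a universal constant, and let $r\ge r_0(K)$. Suppose the flow is $r$-controlled and satisfies $\Ric\ge-(R+2)/r$. Suppose $g(0)$ is $r$-tame and $\diam\,g(0)\ge Kr$. Then, for all $x$,
\[
|B_1(x,C_2\log r)|\ge c(\log r)^2/r,
\]
where $C_2$ and $c$ are universal.
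\end{prop}

\begin{proof}
Put $t_*=r^{-100}$ and $D=Kr/10$, so that $D\gg\sqrt K\,r$. For $t\ge t_*$ let $z_t$ be a centre of $(x,1)$ at time $t$. Write $z=z_{t_*}$, and put $z_t=z$ for $t<t_*$. Let $d=d_0(z,\cdot)$, and let $\varphi$ be the forward solution from $d$ at time $0$. By Lemma \ref{heat}(i), $|\varphi-d|\le1$ for $t\le t_*$. Hence $\varphi(x,1)\le C$, and $\varphi(z_t,t)\le C$ for all $t$.

Choose a universal $c_0$ such that $\varphi(\cdot,t)<c_0$ on a ball about $z_t$ of radius at least $1$ which, for $t\ge t_*$, carries $9/10$ of $\nu_{x,1;t}$. Fix a point $y_\infty$ with $d(y_\infty)\ge4D$.

For $D'\in\{D,2D\}$ put
\[
N_t=\{c_0<\varphi(\cdot,t)<D'\},\qquad h_s=e^{s-\varphi}+e^{s+\varphi-D'}.
\]
The set $N_t$ is bounded, and $|\nabla h_s|\le h_s$. Let $\mathcal S_t$ be the set of maps $S^2\to N_t$ having odd intersection number with paths from $z_t$ to $y_\infty$. For a fixed sphere this condition is locally constant in $t$, by the choice of $c_0$ and the continuity of $\nu_{x,1;t}$. For a weight $u$, let $F_u(t)$ be the infimum of $\int u\,dA_{g(t)}$ over $\mathcal S_t$. We write $F(s,t)$ when $u=1+h_s$.

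\smallskip
\emph{Step 1: existence of minimisers.} Suppose $|\nabla\log u|\le r^C$ and $u\ge1+h_{s_0}$, where $s_0$ is a sufficiently large universal multiple of $\log r$. We claim that, whenever $F_u(t)<100$, the infimum is attained by an embedded sphere in $\{c_0+4\le\varphi\le D'-4\}$.

Take a competitor with weighted area less than $100$. Choose a compact smooth domain in $N_t$ which contains it and $\{c_0+1\le\varphi\le D'-1\}$ in its interior. Enlarge the metric $ug$ in a thin collar so that the boundary becomes convex. In (F5), the first generator with odd intersection number has least area among all such spheres. It is an embedded sphere $\Sigma$, because $M$ contains no projective plane.

Outside the collar, $\Sigma$ has $H=-\partial_n\log u$, so $|H|\le r^C$. By Heintze--Karcher comparison, its area near any point of $\Sigma\cap\{\varphi=c_0+4\}$ or $\Sigma\cap\{\varphi=D'-4\}$ is at least $r^{-C}$. For $s_0$ large this makes the weighted area exceed $100$, so there is no such point. Nor can $\Sigma$ lie entirely beyond one of these levels. Indeed, it separates two unit balls, so its area is at least $cr^{-40}$ by the Poincar\'e inequality. This proves the claim. If $|\nabla\log u|\le2$, the same comparison gives
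\begin{equation}\label{supu}
u\le Cr^{40}\le e^{s_0}\quad\text{on }\Sigma.
\end{equation}

For the weights used below, it follows that $\min(F_u,100)$ is continuous in $t$. A minimiser is a competitor at nearby times. So, to bound the growth of $F_u$ in either time direction, it suffices to estimate on a fixed minimiser the quantity
\begin{equation}\label{var}
\frac d{dt}\int_\Sigma u=-\int_\Sigma u\,(R-\Ric(n,n))+\int_\Sigma\partial_tu.
\end{equation}

\smallskip
\emph{Step 2: very small times.} Let $u=1+h_s$ with $s\ge s_0$. The sphere $\Sigma$ is stable in the metric $ug$, so the scalar curvature of $ug$ has integral at most $8\pi$ over it. That is,
\[
\int_\Sigma R\le8\pi+\int_\Sigma\big(2\Delta\log u+\tfrac12|\nabla\log u|^2\big).
\]
By Lemma \ref{heat}(i) and \eqref{supu}, the absolute value of \eqref{var} is at most $r^{42}/\sqrt t$. Therefore $\min(F(s,\cdot),100)$ changes by less than $1/r$ on $[0,t_*]$.

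\smallskip
\emph{Step 3: area is lost at rate at least $8\pi$.} Let $u=1+h$, where $h=h_{s(t)}$ and $s(t)=s_0+C_3\log(1/t)$. On $\Sigma$ we have $H^2\le h$. Put $I=\int_\Sigma(R-\Ric(n,n))$ and $J=\int_\Sigma\Ric(n,n)$. By \eqref{gauss} and the hypothesis on $\Ric$,
\[
I\ge8\pi-\int_\Sigma h+J,\qquad J\ge-(I+J+200)/r.
\]
Hence $I\ge8\pi-\int_\Sigma h-C/r$. By Lemma \ref{ricci}, \eqref{tang} and Lemma \ref{heat}(i),
\[
\partial_th-h\,(R-\Ric(n,n))\le h\,(s'(t)+C/t).
\]
For $C_3$ large, \eqref{var} is therefore at most $-8\pi+C/r$. Put $s_1=s(t_*)$, which is a universal multiple of $\log r$. Since $F\ge0$ at time $1$, Step 2 gives
\begin{equation}\label{lower}
F(s_1,0)\ge8\pi-C/r\qquad\text{for both choices of }D'.
\end{equation}

Take $D'=2D$ in \eqref{lower}. The weight $1+h_{s_1}$ is at most $3$ where $s_1\le d\le3D/2$. So, at time $0$, no sphere of area at most $1$ bounds a region between $B_0(z,s_1)$ and $B_0(z,3D/2)$. Consequently Lemma \ref{growth} applies to every compact connected domain $\Omega$ with $f(0)\le100$ and
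\begin{equation}\label{adm}
B_0(z,s_1)\subset\Omega\subset B_0(z,D+2r).
\end{equation}
From now on $D'=D$.

\smallskip
\emph{Step 4: area is lost at rate at most $8\pi$.} Put $s_2=2s_1+\log r$. On $[t_*,1]$ let $h$ solve
\[
\partial_th=\Delta h+(R+2)h,\qquad h(\cdot,t_*)=h_{s_2}(\cdot,t_*),
\]
and let $u=1+h$. We have $h\ge h_{s_2}$, since $h_{s_2}$ is a subsolution. By Lemma \ref{heat}(iv), Step 1 applies to $u$.

Vary a minimiser through parallel surfaces. Using $\partial_nu=-uH$, $\Delta u=\nabla^2u(n,n)+H\partial_nu+\Delta_\Sigma u$ and \eqref{gauss}, the second variation becomes
\[
0\le\int_\Sigma\big(\Delta u-uH^2+2uK_\Sigma-u(R-\Ric(n,n))\big).
\]
Also $2K_\Sigma\le R+2+H^2$. So \eqref{var} is at least
\[
\int_\Sigma\big((R+2)h+uH^2-2hK_\Sigma\big)-8\pi\ge-8\pi.
\]
Together with Step 2 this gives, provided $F_u(1)\le2$,
\begin{equation}\label{upper}
F(s_2,0)\le8\pi+F_u(1)+1/r.
\end{equation}

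\smallskip
\emph{Step 5: a surface at the final time.} Let $L$ be a universal multiple of $\log r$, much larger than $s_2$. Apply Lemma \ref{bubble} to $g(1)$, with $\ell=L$ and $y=y_\infty$. Call the resulting surface $\Sigma_1$, and its area $a$. It suffices to prove that $a\ge c(\log r)/r$, so we may assume that $a$ is small.

Let $\psi$ be the backward solution from the signed distance to $\Sigma_1$, negative on the side of $x$. By Lemma \ref{heat}(i), (iii) and (F2), at all times in $(0,t_*]$ we have
\begin{equation}\label{psi}
\begin{gathered}
\psi\le-L+C\log r+3d,\qquad|\psi|\ge d/2\ \text{ where }d\ge D/2,\\
\psi\ge D\ \text{ on }B_0(y_\infty,r).
\end{gathered}
\end{equation}

\emph{Case 1: $\Sigma_1$ is not a sphere.} Then $\int_{\Sigma_1}(R+2)\le Ca$. Let $\Theta$ be the backward solution from the indicator function of the side containing $x$. By \eqref{psi} and Lemma \ref{heat}(ii), for $t\le t_*$ we have $\Theta\ge3/4$ on $B_0(z,s_2)$ and $\Theta\le1/4$ on $B_0(y_\infty,r)$.

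Use Lemma \ref{tv} and the coarea formula, and let $t\searrow0$. We obtain a set of $g(0)$-perimeter at most $Ca$ which contains the first ball and misses the second. It is small by \eqref{dich}. Lemma \ref{growth}, applied to $\Omega=\overline{B_0(z,s_1)}$, gives $Ca\ge f(\log r)\ge\gamma(\log r)/r$.

\emph{Case 2: $\Sigma_1$ is a sphere.} We first show that the function $h$ of Step 4 is at most $1$ on $\Sigma_1$ at time $1$. Let $\Theta$ be the backward solution from the indicator function of $\{|\psi(\cdot,1)|\le1\}$. By Lemma \ref{heat}(iv),
\[
\sup_{\Sigma_1}h(\cdot,1)\le r^C\int h\Theta\Big|_{t=1}\le r^C\int h_{s_2}\Theta\Big|_{t=t_*}.
\]
By Lemma \ref{heat}(ii), $\Theta\le Ce^{\psi/6}$ and $\Theta\le Ce^{-4|\psi|}$. By \eqref{psi}, the last integrand is therefore at most $r^Ce^{s_2-L/6-d/2}$ where $d\le D/2$, and at most $Ce^{s_2-d}$ elsewhere. Since $\Ric\ge-10^{-4}$, volume comparison gives the claim for $L$ large.

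As $h\ge h_{s_2}$, it follows that $\Sigma_1\in\mathcal S_1$, and $F_u(1)\le2a$. By \eqref{lower} and \eqref{upper},
\begin{equation}\label{diff}
F(s_2,0)-F(2s_1,0)\le2a+C/r.
\end{equation}

We now work at time $0$. Replace $d$ in the weights by a smooth function within distance $1$ of it and with gradient at most $2$. The new function $\hat F(s)$ lies between $F(s-1,0)$ and $F(s+1,0)$. It is concave in $e^s$. For almost every $s\in[2s_1+1,s_2-1]$, a minimiser $\Sigma$ therefore satisfies
\[
\hat F'(s)=\int_\Sigma h_s\ge\frac12\int_\Sigma|H|.
\]
Let $\Omega$ be the side of $\Sigma$ containing $z$. By \eqref{supu} it contains $B_0(z,s_1)$. The other side contains $B_0(y_\infty,r)$, so $\Omega$ is small by \eqref{dich}. In particular $\Omega$ contains no $r$-ball, and \eqref{adm} holds.

Lemma \ref{growth} and \eqref{calib} now give $\int_\Sigma H^+\ge\gamma/r$. So $\hat F'\ge\gamma/2r$. Integrating over $s$ and using \eqref{diff}, we get $a\ge c(\log r)/r$.
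\end{proof}

\section{Bounding the curvature in terms of the volume}\label{s8}

\begin{prop}\label{curv}
For every $K\ge1$ there is $\alpha>0$ with the following property. Let $w\le\alpha$, and let $(M^3,g(t))_{t\in[0,1]}$ be a complete flow with
\[
\sec\ge-\alpha,\qquad|\Rm|\le Kw^{-2},\qquad|B_t(y,\rho)|\ge w^5\rho^3\quad\text{for all }y,\ t,\ \rho\le1.
\]
If $|B_1(x,1)|\ge w$, then $R(x,1)\le C\sqrt K\,w^{-2}$.
\end{prop}

\begin{proof}
We will choose a large universal constant $b$, and then a small one $\theta$. Let $\rho=b^{-j}$, $j\ge1$, be the largest such radius with $|B_1(x,b\rho)|\ge b^{3/2}|B_1(x,\rho)|$. Then $|B_1(x,b\rho)|\ge w(b\rho)^{3/2}$. By volume comparison, $|B_1(x,\rho)|\ge c(b)w\rho^{3/2}$, and hence $\rho\ge c(b)w^{2/3}$.

Rescale so that $\rho$ becomes $1$, put $\tau=\theta w/\rho$, and translate time so that the final time is $\tau$. Write $V(s)=|B_\tau(x,s)|$ and $W=V(1)$. Then
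\begin{equation}\label{scales}
V(b)\ge b^{3/2}W,\qquad\tau\le C(b)\theta W,\qquad\tau\le C(b)w^{1/3},\qquad|\Rm|\le K/\tau^2.
\end{equation}
We must show that $R(x,\tau)\le C\sqrt K/\tau^2$.

After parabolic rescaling, the flow on $[-\tau,\tau]$ is $\tau^{-1/2}$-controlled, with $K$ replaced by $2K$. So Lemma \ref{heat} applies on $[0,\tau]$. In the present units the error in (iii) is $o(1)$ as $w\to0$, and Lipschitz solutions change by at most $C\sqrt K$. Let $z_t$ be centres of $(x,\tau)$, let $z=z_0$, and let $\psi$ be the backward solution from $d_\tau(x,\cdot)$.

\smallskip
\emph{Step 1: volumes.} Let $s\ge1$. By Lemma \ref{heat}(ii) with $\lambda=\tau^{-1/2}$, the forward solution from the indicator function of $B_t(z_t,s+1)$ at time $t$ is $1-o(1)$ on $B_\tau(x,s)$ at time $\tau$. Its integral grows by at most a bounded factor. Hence
\begin{equation}\label{vlow}
|B_t(z_t,s+1)|\ge cV(s).
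\end{equation}

Next, suppose $\psi(y,t)\le2$. Let $f$ be the forward solution from the indicator function of $B_t(y,1)$. We claim that
\begin{equation}\label{vup}
\tfrac12|B_t(y,1)|\le\int_{B_\tau(x,5)}f(\cdot,\tau)+C\tau.
\end{equation}
The backward solution $\Theta$ from the indicator function of $B_\tau(x,5)$ is $1-o(1)$ on $B_t(y,1)$, and $\frac d{dt}\int f\Theta=-\int Rf\Theta$. So it suffices to show that $\int R^+f\le C$ at each time $t'>t$.

Let $\varphi$ be the forward solution from $d_t(y,\cdot)$, so that $f\le Ce^{-10\varphi}$. Let $p_0$ minimise $\varphi(\cdot,t')$. A centre of $(p,t')$ at time $t$ lies within distance $\varphi(p,t')+o(1)$ of $y$. Applying Lemma \ref{heat}(iii) to the backward solution from $d_{t'}(p_0,\cdot)$, we get $d_{t'}(p_0,p)\le4\varphi(p,t')+o(1)$. Thus $f\le Ce^{-2d_{t'}(p_0,\cdot)}$. Summing (F4) over a covering by unit balls proves \eqref{vup}.

Taking $(y,t)=(z,0)$ in \eqref{vup}, with $\theta$ small, gives
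\begin{equation}\label{vz}
|B_0(z,1)|\le CW.
\end{equation}

\smallskip
\emph{Step 2: $\psi(\cdot,0)\ge2$ outside $B_0(z,11)$.} The function $\vartheta(y,t)=\int d_t(y,\cdot)\,d\nu_{x,\tau;t}$ is continuous and equals $d_t(y,z_t)+o(1)$. Suppose $\vartheta(y,t)=10$ and $\psi(y,t)\le2$. By Lemma \ref{heat}(ii), the function $f$ of Step 1 is $o(1)$ on $B_\tau(x,5)$ at time $\tau$. Then \eqref{vlow}, \eqref{vup} and volume comparison give $cW\le o(1)W+C\tau$. For $\theta$ small this contradicts \eqref{scales}. So $\psi>2$ on $\{\vartheta=10\}$. The maximum principle on $\{\vartheta\ge10\}$ proves the claim.

\smallskip
\emph{Step 3: a two-convex function.} We work at time $0$, in the ball $B=B_0(z,b+1)$. By \eqref{vlow}, $|B|\ge cb^{3/2}W$. Put $\lambda=b^{-5/4}$, and minimise $P(E;B)-\lambda|E|$ among the sets with
\[
B_0(z,14)\subset E\subset B,\qquad|E|\le b^{5/4}W.
\]
By \eqref{vz}, the minimum is at most $CW$. If $|E|\ge b^{5/4}W/2$, the Poincar\'e inequality on $B$ shows that the functional is at least $(cb^{1/4}-1)W$. So, for $b$ large, the volume constraint is inactive, and $\partial E\cap B$ has $H\ge\lambda$ in the viscosity sense. Moreover $E$ does not contain $B_0(z,b/4)$.

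Hence $m=d_0(B\setminus E,\cdot)$ satisfies $1\le m\le b/2$ on $B_0(z,13)$. By comparison, $\nabla^2m\le2g$ and $\Delta m\le-\lambda/2$ there, if $\alpha$ is small. So $e^{-3m}$ is semiconvex on this ball. Almost everywhere, the eigenvalues of its Hessian are $3e^{-3m}$ times $3,\kappa_1,\kappa_2$, where $\kappa_i\ge-2$ and $\kappa_1+\kappa_2\ge\lambda/2$.

Let $\sigma(S)$ denote the sum of the two smallest eigenvalues of a symmetric tensor $S$. This is a concave function of $S$. Mollifying $e^{-3m}$ (see \cite{Wu}), cutting off and multiplying by a constant, we obtain a smooth, compactly supported, $1$-Lipschitz function $\varphi_0$ with
\[
\sigma(\nabla^2\varphi_0)\ge3\beta_0\ \text{ on }B_0(z,12),\qquad\nabla^2\varphi_0\ge-\tau^{-C}g\ \text{ on }M.
\]
Here $\beta_0\in(0,1)$ is universal.

\smallskip
\emph{Step 4: the maximum principle.} Let $\varphi$ be the forward solution from $\varphi_0$. Let $h$ solve $\partial_th=\Delta h+(R+2)h$, with $h=\tau^{-C'}e^{(\psi-2)/\sqrt\tau}$ at time $0$. Put
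\[
S=\nabla^2\varphi-\beta(t)(g+2t\Ric)+hg,\qquad\beta(t)=\beta_0-C'\alpha K(t/\tau+\sqrt t),
\]
where $C'$ is large. For $\alpha$ small, $\beta\ge\beta_0/2$. By Steps 2 and 3, $\sigma(S)>0$ at time $0$. The same holds outside a compact set for all $t\in[0,\tau]$, because $h\to\infty$ at infinity.

Both $\nabla^2\varphi$ and $g+2t\Ric$ solve the Lichnerowicz heat equation. So, in an evolving orthonormal frame,
\[
\heat S_{ij}=2R_{ikjl}S_{kl}-\beta'(g+2t\Ric)_{ij}+h\big((R+2)g-2\Ric\big)_{ij}.
\]
Suppose the eigenvalues $S_1\le S_2\le S_3$ of $S$ satisfy $S_1+S_2=0$ at a first time. Then $S_3\ge0$. The trace of the right side over the first two eigenvectors is
\[
2\Ric_{33}S_3+|\beta'|\big(2+2t(R-\Ric_{33})\big)+2h(2+\Ric_{33}).
\]
We have $\Ric\ge-2\alpha$. By Lemma \ref{heat}(i), $S_3\le CK(1/\tau+1/\sqrt t)+h$. So the trace is positive for $C'$ large, which is a contradiction. Hence $\sigma(S)\ge0$, and in particular $\operatorname{tr}S\ge0$.

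Let $\Theta$ be the backward solution from the indicator function of $B_\tau(x,\sqrt\tau)$. Then $\Theta\le Ce^{-2\psi/\sqrt\tau}$. We have $\psi\ge0$ and $\psi(\cdot,0)\ge d_0(x,\cdot)-C\sqrt K$. So Lemma \ref{heat}(iv) gives
\[
h(x,\tau)\le\tau^{-C}\int e^{-(2+\psi)/\sqrt\tau}\Big|_{t=0}=o(1).
\]
Evaluating $\operatorname{tr}S\ge0$ at $(x,\tau)$, we conclude that
\[
c\,\tau R(x,\tau)\le|\Delta\varphi|(x,\tau)+1\le C\sqrt K/\tau.\qedhere
\]
\end{proof}

\section{Non-collapsed three-manifolds with Ricci curvature bounded from below}\label{s9}

Fix a large universal constant $K$. Then choose $c_*$ and $w_0$ small depending on $K$. We say that a flow has property $\mathcal P(w,T)$ if
\[
|\Rm|\le\frac K{wt}\quad\text{and}\quad|B_t(y,\sqrt t)|\ge wt^{3/2}\qquad\text{for all }y\text{ and }0<t\le T.
\]

\begin{lemm}\label{boot}
Let $(M^3,g(t))$ be a smooth, complete, simply connected flow with $\Ric$ bounded below. Suppose $g(0)$ satisfies {\rm(a)}, satisfies {\rm(b)} with $v=w\le w_0$, and has diameter at least $1$. If $T\le c_*w$, then $\mathcal P(w,T)$ implies $\mathcal P(4w,T)$.
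\end{lemm}

\begin{proof}
By Lemma \ref{ricci}, on $(0,T]$ we have
\begin{equation}\label{low}
\Ric\ge-2(1+tR)\ge-CK/w\ge-\delta/T,\qquad\sec\ge-2/t.
\end{equation}
Here $\delta=CKc_*$ is as small as we wish. By (F2), the diameter stays at least $1/2$.

We first note that
\begin{equation}\label{crude}
|B_s(y,\rho)|\ge w^8\rho^3\qquad\text{for }s\le t\le T\text{ and }\rho\le\sqrt t.
\end{equation}
By volume comparison it suffices to prove a bound $cw^7\rho^3$ for $\rho=\sqrt t$. This is clear if $s=0$ or $\sqrt s\ge w^2\rho$. Otherwise put $\ell=\sqrt s/w$. The ball $B_0(y,\rho/4)$ contains at least $cw(\rho/\ell)^3$ points at mutual distance at least $\ell$. By (F2), their balls of radius $\sqrt s$ at time $s$ are disjoint. So $|B_s(y,\rho)|\ge cw^5\rho^3$.

\smallskip
\emph{Step 1: first use of Proposition \ref{key}.} Given $t\le T$, rescale $[0,t]$ to $[0,1]$, and put $r^2=C\Gamma/w$ with $C$ large. By \eqref{low} and \eqref{crude} the flow is $r$-controlled, and $\Ric\ge-2t(R+2)\ge-(R+2)/r$. Since $tr^2\le C\Gamma c_*$, the initial metric is $r$-tame with $q=0$ and has diameter at least $Kr$. Put $L=C_2\log r$, which is comparable to $\log(1/w)$. In the original units, the proposition gives
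\begin{equation}\label{first}
|B_t(y,L\sqrt t)|\ge c\sqrt{wt}\,(L\sqrt t)^2\qquad\text{for all }y\text{ and }t\le T.
\end{equation}
Volume comparison down to radius $\sqrt t$ loses a factor of at most $CL^3e^{C\sqrt\delta L}$. Hence
\begin{equation}\label{unit}
|B_t(y,\sqrt t)|\ge w^{0.6}t^{3/2}.
\end{equation}
This is the volume part of $\mathcal P(4w,T)$.

\smallskip
\emph{Step 2: the metric $g(t)$ at scale $L\sqrt t$.} Consider the metric $t^{-1}g(t)$. It satisfies $\Ric\ge-e$, where $e=2t(R+2)\in[0,1]$. By (F4), the integral of $e$ over each unit ball is at most $Cw$. Let $P_s$ be the heat semigroup of this fixed metric. The Li--Yau bound and \eqref{unit} give
\[
P_se\le\min\{1,\ Cw^{0.4}\max(1,s^{-3/2})\}.
\]
So $q=\int_0^\infty e^{-s}P_se\,ds$ satisfies $\Delta q=q-e$ and $0\le q\le w^{1/4}$. The gradient estimate for $P_s$, applied to $q=P_sq-\int_0^sP_{s'}\Delta q\,ds'$ with $s=w^{1/4}$, gives $|\nabla q|\le Cw^{1/8}$. Since $\Ric\ge\Delta q-q$, the conditions on $q$ in the definition of tameness hold at scale $L$.

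In the original units we also have $Rg-\Ric\ge-Cg$. Where $tR\ge4$ this follows from \eqref{tang}, and elsewhere from \eqref{low}. Finally, $CL^2t\le\eta$ for $w_0$ small.

\smallskip
\emph{Step 3: second use of Proposition \ref{key}.} Put $\tau=c'L\sqrt w\,t$ with $c'$ small, and suppose $t+\tau\le T$. Rescale $[t,t+\tau]$ to $[0,1]$, and put $r=L\sqrt{t/\tau}$. By \eqref{first} and Step 2, the initial metric is $r$-tame. Also $r^2=L/(c'\sqrt w)$, so that
\[
|\Rm|\le K\tau/(wt)\le Kr^2,\qquad\Ric\ge-4t(R+2)\ge-(R+2)/r.
\]
The remaining hypotheses follow from \eqref{low}, \eqref{crude} and the diameter bound. In the original units we obtain
\[
|B_{t+\tau}(y,\rho)|\ge c\sqrt{wt}\,\rho^2,\qquad\text{where }\rho=C_2\sqrt\tau\log r.
\]
Every time in $(0,T]$ has the form $t+\tau$.

\smallskip
\emph{Step 4: the curvature bound.} The ratio $\rho^2/t$ is comparable to $\sqrt wL^3$, so it tends to $0$ with $w$. Rescale $[t+\tau-\rho^2,t+\tau]$ to $[0,1]$, and put $w'=c\sqrt{wt}/\rho$, where we may take $c\le1/2$. Then $w'$ is comparable to $w^{1/4}L^{-3/2}$. By \eqref{low}, \eqref{unit} and $\mathcal P(w,T)$, Proposition \ref{curv} applies with $w'$ in place of $w$. In the original units it gives $R\le C\sqrt K/(wt)$. Since $\sec\ge-2/t$, we conclude that
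\[
|\Rm|\le\frac{C\sqrt K}{wt}\le\frac K{4wt}\qquad\text{on }(0,T],
\]
provided $K$ was chosen large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start with the flow given by (F1). It has bounded curvature at positive times, so by Shi's theorem it continues as long as the curvature stays bounded.

Lift it to the universal cover $\tilde M$, which also satisfies (a) and (b). Put $\ell_0=\min\{1,\diam\,\tilde M\}$, and rescale lengths by $1/\ell_0$. The new initial metric satisfies (a), satisfies (b) with $\hat v=v/\ell_0^3$, and has diameter at least $1$. Since $\hat v\le C$, the number $w_*=\min\{\hat v,w_0\}$ is at least $c\hat v$.

By (F1), $\mathcal P(w,T_0)$ holds for some $w\le w_*$ and some $0<T_0\le c_*w$. Applying Lemma \ref{boot} finitely many times gives $\mathcal P(w_*,T_0)$. Now let $T\le c_*w_*$ be maximal such that the flow exists and satisfies $\mathcal P(w_*,T)$. By Lemma \ref{boot} it satisfies $\mathcal P(4w_*,T)$. If $T<c_*w_*$, the flow would therefore continue past $T$ with $\mathcal P(w_*,\cdot)$ still valid. So $T=c_*w_*$.

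Scaling back, the lifespan is at least $cv/\ell_0\ge cv$, and (c$_t$) holds. Lemma \ref{ricci} gives (a$_t$). Then (d$_t$) follows from (a$_t$) and (F2).

It remains to prove (b$_t$). Work in the rescaled cover. Put $\ell=1/100$, and choose $y$ with $d_0(x,y)=10\ell$. Let $t\le c_*w_*$. After rescaling time by $t$, Lemma \ref{bubble} gives a surface $\Sigma$ at time $t$ in $B_t(x,3\ell)\setminus B_t(x,\ell)$ which separates $x$ from $y$. Let $\Theta$ be the backward solution from the indicator function of the side containing $x$. By Lemma \ref{tv},
\[
\int|\nabla\Theta|\le C\int_\Sigma(tR+2)\le C\big(t+|B_t(x,3\ell)|\big).
\]
The backward solution from the signed distance to $\Sigma$ changes by at most $C\sqrt{Kc_*}\ll\ell$. So Lemma \ref{heat}(ii) gives $\Theta\ge3/4$ on $B_0(x,\ell/4)$ and $\Theta\le1/4$ on $B_0(y,\ell/4)$. Let the time tend to $0$ and apply the Poincar\'e inequality of $g(0)$. We get
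\[
|B_0(x,\ell)|\le C\big(t+|B_t(x,3\ell)|\big).
\]
The term $t$ can be absorbed on the left, since $t\le c_*w_*$. In the original units, the balls of $\tilde M$ therefore satisfy $|\tilde B_t(x,1/4)|\ge c|\tilde B_0(x,2)|$.

Let $N_t(\rho)$ be the number of deck transformations which move $x$ by less than $\rho$ at time $t$. After decreasing $c$, (d$_t$) gives $N_t(1/2)\le N_0(1)$. Hence, on $M$,
\[
|B_t(x,1/4)|\ge\frac{|\tilde B_t(x,1/4)|}{N_t(1/2)}\ge c\,\frac{|\tilde B_0(x,2)|}{N_0(1)}\ge c\,|B_0(x,1)|\ge cv.\qedhere
\]
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Flow each manifold of the sequence by Theorem \ref{main}. By (a$_t$)--(c$_t$) and Hamilton's compactness theorem, a subsequence converges smoothly on $(0,cv)$, and the estimates pass to the limit. By (d$_t$), the time slices of the limit converge to the given metric space as $t\searrow0$, as in \cite[Section 9]{Si}.

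(ii) The metric $g(1)$ satisfies $|B(x,\rho)|\ge cv\rho^3$ for all $x$ and $\rho$. Since it has bounded curvature, the proof of Theorem \ref{main} can be started from the flow $g(1+t)$ itself. Applying it at all scales $\rho$ gives
\[
\frac t{1+t}\sup_M|\Rm(g(1))|=t\sup_M|\Rm(g(1+t))|\le\frac Cv\qquad\text{for all }t>0.
\]
Now let $t\to\infty$.
\end{proof}

\end{document}
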